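\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\title{Global solutions in a scaling-critical space\\
for the non-cutoff Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-cutoff Boltzmann equation in $\R^3$ is considered for hard potentials and
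Maxwellian molecules. A global solution is constructed whenever the datum is close
to the Maxwellian in relative entropy and in a polynomially weighted $L^3_{x,v}$
norm, which is invariant under the space-time scaling. Bounded data of arbitrary
amplitude give solutions which are bounded uniformly in time, and smooth if the
datum stays away from vacuum. A scaling-critical continuation criterion of
Prodi--Serrin type is also proved for large solutions. The main tool is a
Strichartz type estimate, derived from compensated integrability, which tolerates
velocity derivatives of any order in the source term.
\end{abstract}

\section{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
for a particle density $f(t,x,v)\ge0$, where $t\ge0$ and $x,v\in\R^3$. The
equation is invariant under
\begin{equation}\label{eq:scale}
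f(t,x,v)\longmapsto\lambda f(\lambda t,\lambda x,v),\qquad\lambda>0.
\end{equation}

Morimoto and Sakamoto \cite{MS} solved \eqref{eq:B} globally, without angular
cutoff, for perturbations of the Maxwellian which are small in
$\tilde L^2_v(B^{3/2}_{2,1})$. The index $3/2$ is critical for the embedding into
$L^\infty_x$. The spaces which are critical for \eqref{eq:scale} lie a full
derivative lower: they are $\dot B^{1/2}_{2,1}\subset\dot H^{1/2}\subset L^3$.
Our purpose is to show that smallness at this lower level already prevents
singularities, as it does in Kato's theorem \cite{Kato} for the Navier--Stokes
equations.

The collision operator is
\begin{gather*}
Q(f,g)(v)=\int_{\R^3}\int_{\mathbb S^2}B\,(f'_*g'-f_*g)\,d\sigma dv_*,\\
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,
\end{gather*}
where $f_*=f(v_*)$, $g'=g(v')$, and so on. We take
$B=|v-v_*|^\gamma b(\cos\theta)$, with $\theta$ the angle between $v-v_*$ and
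$\sigma$. After symmetrization, $b$ vanishes for $\theta>\pi/2$. On $(0,\pi/2]$ we
suppose that it is smooth and that
\begin{equation}\label{eq:kernel}
K^{-1}\theta^{-2-\nu}\le b(\cos\theta)\le K\theta^{-2-\nu},\qquad
0<\nu<2,\quad0\le\gamma\le1,\quad\gamma+\nu\le2.
\end{equation}
This covers all hard inverse power laws, Maxwellian molecules, and angular
singularities of every order.

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, $\jp v=(1+|v|^2)^{1/2}$ and
$\|F\|_{L^p_q}=\|\jp v^qF\|_{L^p_v}$. We measure the distance to equilibrium by
\[
\cE(f)=H(f)+\|\jp v^k(f-\mu)\|^3_{L^3_{x,v}},\qquad
H(f)=\iint\Big(f\log\frac f\mu-f+\mu\Big)dxdv.
\]
Weak and regular solutions are defined in Section \ref{S2}. For weak solutions,
suprema in time are essential suprema.

\begin{thm}\label{main}
Assume \eqref{eq:kernel}. There is $k_0$ such that for each $k\ge k_0$ one can
find $\varepsilon_0,C>0$ with the following property. If $f_0\ge0$ and
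$\cE(f_0)\le\varepsilon_0$, then \eqref{eq:B} has a global weak solution $f\ge0$.
It satisfies the local conservation laws of mass, momentum and energy, the estimate
\begin{equation}\label{eq:main}
\sup_{t\ge0}\cE(f(t))+\int_0^\infty\!\!\int_{\R^3}\|f-\mu\|^4_{L^1_4}\,dxdt
\le C\cE(f_0),
\end{equation}
and the following assertions.
\begin{enumerate}
\item[(i)] For every $3<p\le\infty$,
\[
\sup_{t\ge0}\|\jp v^k(f(t)-\mu)\|_{L^p_{x,v}}
\le C_p\big(1+\|\jp v^k(f_0-\mu)\|_{L^p_{x,v}}\big).
\]
\item[(ii)] Suppose that $\jp v^kf_0\in L^\infty$ and that, for some
$\delta_0,r_0\in(0,1)$,
\begin{equation}\label{eq:low}
f_0(x,v)\ge\delta_0\quad\text{for all $x$ and }|v|\le r_0.
\end{equation}
If $\gamma=0$, suppose also that $\jp v^qf_0\in L^\infty$ for all $q$. Then $f$ is
$C^\infty$ for $t>0$, and $\jp v^q\partial^\alpha f$ is bounded on
$[\tau,T]\times\R^6$ for all $q$, $\alpha$ and $0<\tau<T<\infty$.
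\item[(iii)] Suppose in addition that $\gamma+\nu<1$, as is the case for inverse
power laws, and that $|\partial^\alpha f_0|\le C_\alpha e^{-c|v|^2}$ for some
$c>0$ and all $\alpha$. Then $\jp v^q(|f|+|\nabla_{x,v}f|)$ is bounded on
$[0,T]\times\R^6$ for all $q$ and $T$, and $f$ is the only non-negative solution
with this property.
\end{enumerate}
\end{thm}

Only $\cE(f_0)$ is assumed to be small. The number $\varepsilon_0$ does not depend
on any of the quantities in (i)--(iii). For this reason the Maxwellian can be
scaled away.

\begin{cor}\label{vac}
If $f_0\ge0$ and $\|\jp v^kf_0\|^3_{L^3_{x,v}}\le\varepsilon_0/2$, then
\eqref{eq:B} has a global weak solution with
$\sup_{t\ge0}\|\jp v^kf(t)\|_{L^p_{x,v}}\le C_p\|\jp v^kf_0\|_{L^p_{x,v}}$ for
every $3\le p\le\infty$.
\end{cor}

For large solutions on $\TT^3_L=(\R/L\mathbb Z)^3$ we obtain a criterion which is
invariant under \eqref{eq:scale}. Throughout the paper, $l=23+10/\nu$.

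\begin{thm}\label{crit}
Assume \eqref{eq:kernel}. Let $T<\infty$, and let $f$ be a regular solution on
$[0,T)\times\TT^3_L$ whose datum satisfies \eqref{eq:low}. If
\[
f\in L^{q_1}\big(0,T;L^{q_2}(\TT^3_L;L^2_l)\big),\qquad
\frac1{q_1}+\frac3{q_2}=1,\quad4\le q_2\le\infty,
\]
then $f$ continues as a regular solution beyond $T$.
\end{thm}

We add some comments. If $f_0=\mu+\sqrt\mu\,g_0$, then
$\cE(f_0)\lesssim\|g_0\|^2_{L^2_{x,v}}+\|g_0\|^3_{L^3_{x,v}}$. Hence it suffices
that $g_0$ be small in $(L^2_v\cap L^3_v)(B^{1/2}_{2,1})$. Compared with
\cite{MS}, this saves one derivative in $x$, at the price of $L^3$ integrability in
$v$. The density of $f_0$ may be unbounded, and in (ii) and (iii) it may be
arbitrarily large. The exponent $3$ cannot be lowered without solving the large
data problem. Indeed, if smallness in $L^p$ with some $p<3$ sufficed for the
$L^\infty$ bound, then \eqref{eq:scale} would give a global bounded solution for
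every non-negative $f_0\in C_c^\infty$. We do not claim uniqueness for rough data
or smoothing for unbounded data, and we do not treat soft potentials. No attempt is
made to optimize the weights.

Let us describe earlier work. Global non-cutoff solutions near $\mu$ were first
constructed by Gressman and Strain \cite{GS} and by Alexandre, Morimoto, Ukai, Xu
and Yang \cite{AMUXY}. The regularity in $x$ was lowered in \cite{MS}, following
the cutoff result \cite{DLX}. It was then lowered to the Wiener algebra in
\cite{DLSS,DSU}, and to $L^\infty$ in \cite{AMSY,SS}. For very soft potentials,
Chen, Nguyen and Yang \cite{CNY} reached a norm which is critical for a scaling
involving $v$. Each of these theorems requires smallness of a norm that controls a
supremum in $x$. The same is true near vacuum \cite{Cha}. For data that are small
only in $L^3$, as far as we know, only renormalized solutions \cite{AV} were
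available.

With angular cutoff more is known. Ars\'enio \cite{Ar} used the Strichartz
estimates of Castella and Perthame \cite{CP} to obtain global solutions for small
$L^3$ data. Critical spaces near vacuum were studied further in
\cite{CDP,CSZ,HJKL,Ni}. Near $\mu$, large amplitudes were allowed in \cite{DHWY};
see also the recent sharp results \cite{CGSZ,CSZ2} for hard spheres. These arguments
estimate the gain and loss terms separately, and both terms are infinite under
\eqref{eq:kernel}.

For large non-cutoff solutions, Imbert and Silvestre \cite{IS} proved smoothness
under bounds on the mass, energy and entropy densities which are uniform in
$(t,x)$. Other criteria of pointwise type are given in \cite{HST,FRW,GHS}. Theorem
\ref{crit} asks only for integrability in $(t,x)$, though of a weighted $L^2_v$
norm. Its proof reduces the question to \cite{IS}.

The difficulty is that $Q(f,\cdot)$ is a diffusion of order $\nu$ whose
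coefficient, at the critical level, is unbounded, rough and possibly degenerate.
It cannot be treated as a source in Duhamel's formula, and the usual hypoelliptic
estimates are not available. We use instead the compensated integrability of Serre
\cite{Se1,Se2}. Serre applied it to the moments of $f$, which satisfy conservation
laws. We apply it to the moments of nonlinear functions of $f$, essentially
$(\jp v^kf)^3$. The resulting tensor is not divergence free. However, its
divergence involves the collision term only through five velocity integrals, in
which the singular part has a good sign. The remainder is quartic in $f$, and it is
bounded by the same determinant that Serre's inequality controls. This closes the
estimate at the exponent $3$, with no lower bound on the density. Close to $\mu$,
the entropy production supplies integrability in time, so no fluid-type system is
needed.

The plan is as follows. Section \ref{S2} collects the known results that we use.
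Section \ref{S3} proves the Strichartz type estimate. Section \ref{S4} bounds the
collision term at a fixed point $(t,x)$, and Section \ref{S5} combines the two into
a priori estimates. The theorems are proved in Section \ref{S6}. A lower bound used
there is postponed to the Appendix.

\section{Preliminaries}\label{S2}
We write $\cT=\partial_t+v\cdot\nabla_x$, $c_\theta=\cos(\theta/2)$ and
$s_\theta=\sin(\theta/2)$. An integral $\int B\cdots$ is taken over
$(v,v_*,\sigma)$. Unless stated otherwise, constants depend only on $B$ and $k$. In
particular they do not depend on $p$, $L$ or $T$.

Since $|v'-v_*|=c_\theta|v-v_*|$ and $|v'-v|=s_\theta|v-v_*|$, polar coordinates
give the usual changes of variables: for $\Phi,F\ge0$ and $\beta\ge0$,
\begin{align}
\iint\Phi(\theta)|v-v_*|^\beta F'\,d\sigma dv
&=\iint\Phi(\theta)c_\theta^{-3-\beta}|v-v_*|^\beta F\,d\sigma dv,\label{eq:reg}\\
\iint\Phi(\theta)|v-v_*|^\beta F'\,d\sigma dv_*
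&=\iint\Phi(\theta)s_\theta^{-3-\beta}|v-v_*|^\beta F_*\,d\sigma dv_*.
\label{eq:sing}
\end{align}
For a test function $\varphi$, the principal value
$K_\varphi=\int_{\mathbb S^2}B(\varphi'-\varphi)d\sigma$ is continuous in
$(v,v_*)$, and
\begin{equation}\label{eq:weak}
\int Q(f,f)\varphi\,dv=\iint ff_*K_\varphi\,dvdv_*,\qquad
|K_\varphi|\lesssim\|\varphi\|_{W^{2,\infty}}\jp v^3\jp{v_*}^3.
\end{equation}

\begin{defi}
A weak solution is a non-negative $f\in L^2_{\rm loc}([0,\infty)\times\R^3;L^1_3)$
which satisfies \eqref{eq:B}, with its initial condition, in the sense of
distributions, $Q$ being defined by \eqref{eq:weak}. A regular solution on
$I\times\TT^3_L$ is a non-negative $C^\infty$ solution all of whose derivatives
decrease rapidly in $v$, uniformly on compact subsets of $I\times\TT^3_L$.
\end{defi}

On $\TT^3_L$, the functionals $H$ and $\cE$ are integrals over one period. Put
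\[
\cD(F,h)=\int BF_*(h'-h)^2,\qquad
D(f)=\frac14\int B(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}.
\]
Regular solutions satisfy the $H$-theorem
\begin{equation}\label{eq:H}
H(f(t))+\int_0^t\!\!\int D(f)\,dxd\tau\le H(f_0).
\end{equation}
We also have, as in \cite{ADVW},
\begin{equation}\label{eq:ADVW}
\int B\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)^2\le D(f),\qquad
\cD(f,\sqrt f)\le D(f)+C\|f\|^2_{L^1_1}.
\end{equation}
The first inequality is elementary. The second follows from
$D(f)=\int Bf_*f\log(f/f')$, the bound $x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2$, and
\eqref{eq:reg}.

The triple norm is $\tn h^2=\cD(\mu,h)+\cD(h^2,\sqrt\mu)$. Let $\mathbf P$ be the
orthogonal projection of $L^2_v$ onto the span of $\sqrt\mu$, $v_i\sqrt\mu$ and
$|v|^2\sqrt\mu$. The linearized operator has the quadratic form
\[
(\mathcal Lh,h)=\frac14\int B\big(\sqrt{\mu'_*}\,h'+\sqrt{\mu'}\,h'_*
-\sqrt{\mu_*}\,h-\sqrt\mu\,h_*\big)^2.
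\]

\begin{lem}[{\cite[Sections 2 and 3]{AMUXY}; see also \cite{GS2}}]\label{triple}
Under \eqref{eq:kernel}, for $F\ge0$,
\begin{gather*}
\|h\|_{H^{\nu/2}}\lesssim\tn h\lesssim\|\jp vh\|_{H^{\nu/2}},\qquad
\tn{(\mathbf I-\mathbf P)h}^2\lesssim(\mathcal Lh,h),\\
\cD(F,h)\lesssim\|F\|_{L^1_4}\tn h^2.
\end{gather*}
\end{lem}

The next two results are used only in Section \ref{S6}. The first is the smooth
case of the well-posedness and propagation of regularity theorems of He and Jiang
\cite{HJ}; see also \cite{LLX}. The period is reduced to $1$ by \eqref{eq:scale}.

\begin{lem}\label{local}
Let $f_0\ge0$ be smooth on $\TT^3_L\times\R^3$, with all derivatives rapidly
decreasing in $v$, and let $\inf_x\int f_0dv>0$. Then \eqref{eq:B} has a unique
regular solution on $[0,T]\times\TT^3_L$ for some $T>0$.
\end{lem}

\begin{lem}[{\cite[Theorem 1.2]{IS}}]\label{IS}
Let $f$ be a regular solution on $[0,T)\times\TT^3_L$ such that, for all $(t,x)$,
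\[
\int f\,dv\ge M^{-1},\qquad\int\jp v^2f\,dv\le M,\qquad\int f\log f\,dv\le M.
\]
Then $|\jp v^q\partial^\alpha_{t,x,v}f|\le C(q,\alpha,\tau,M)$ for
$0<\tau\le t<T$. When $\gamma=0$, the constant also depends on the numbers
$\|\jp v^jf_0\|_{L^\infty}$, $j\ge0$. It does not depend on $L$.
\end{lem}

\section{A Strichartz type estimate}\label{S3}
Let $\omega$ be the finite measure $\jp v^{-4}dv$. For non-negative functions of
$v$ and $r\ge2$ we set
\[
[F]_r=\sup_{\lambda>0}\lambda\,\omega(F>\lambda)^{1/r},\qquad
\cN_r(u)=\int_0^\infty\omega(u>\lambda)^{2-1/r}d\lambda,\qquad\cN=\cN_2.
\]
It follows directly from these definitions that, for $p\ge3$,
\begin{equation}\label{eq:N}
\int F\,d\omega\lesssim[F]_2,\qquad[F]^p_{2p/3}\le\cN(F^p),\qquad
\cN(u)\lesssim\|u\|_{L^1_v}.
\end{equation}
With $\xi=(\xi_0,\dots,\xi_3)=(1,v)$, define the $4\times4$ matrix
$S[u]=\int\jp v^{-2}\,\xi\otimes\xi\,u\,dv$.

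\begin{lem}\label{det}
For $0\le u\in L^1_v$ we have $\cN(u)\lesssim(\det S[u])^{1/4}$.
\end{lem}

\begin{proof}
Every bounded measurable set $\Gamma\subset\R^4$ satisfies
$(\det\int_\Gamma z\otimes z\,dz)^{1/4}\gtrsim|\Gamma|^{3/2}$. Indeed, both sides
are invariant under $SL_4(\R)$, so we may suppose that the matrix is scalar. The
left side is then $\frac14\int_\Gamma|z|^2dz$, which for a given volume is smallest
on a centered ball.

Given $E\subset\R^3$, take $\Gamma=\{\tau\xi:v\in E,\ 0<\tau<\jp v^{-1}\}$. Since
$dz=\tau^3d\tau dv$,
\[
|\Gamma|=\frac14\omega(E),\qquad
\int_\Gamma z\otimes z\,dz=\frac16\int_E\jp v^{-6}\xi\otimes\xi\,dv\le S[\one_E].
\]
Thus $(\det S[\one_E])^{1/4}\gtrsim\omega(E)^{3/2}$. Finally,
$S[u]=\int_0^\infty S[\one_{u>\lambda}]d\lambda$, and $\det^{1/4}$ is superadditive
on non-negative matrices by Minkowski's inequality.
\end{proof}

Serre's inequality \cite{Se1,Se2} reads as follows in $\R^4$. Let $S$ be an
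integrable, compactly supported field of symmetric non-negative matrices whose
row-wise divergence is a finite measure. Then
\begin{equation}\label{eq:Serre}
\|(\det S)^{1/4}\|_{L^{4/3}(\R^4)}\lesssim|\operatorname{Div}S|(\R^4).
\end{equation}
Let $\mathfrak A$ consist of the five functions $1$ and
$1+\frac12\xi_i\jp v^{-2}$, $0\le i\le3$. Each $a\in\mathfrak A$ satisfies
\begin{equation}\label{eq:a}
3/4\le a\le3/2,\qquad|\nabla a|\lesssim\jp v^{-2},\qquad
|\nabla^2a|\lesssim\jp v^{-3}.
\end{equation}

\begin{prop}\label{Str}
Let $I=[t_1,t_2]$ with $t_2-t_1\le L$. Let $u\ge0$ be $C^1$ on
$I\times\TT^3_L\times\R^3$, and rapidly decreasing in $v$ together with its first
derivatives. Put $J_a=\int a\,\cT u\,dv$. Then
\[
\sup_{t\in I}\|u(t)\|_{L^1_{x,v}}+\|\cN(u)\|_{L^{4/3}(I\times\TT^3_L)}
\lesssim\|u(t_1)\|_{L^1_{x,v}}
+\sum_{a\in\mathfrak A}\int_I\!\int(J_a)_+\,dxdt.
\]
\end{prop}

\begin{proof}
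Denote the right side by $Y$. We have
\[
\int_{t_1}^t\!\int J_a\,dxd\tau=\iint a\,u(t)\,dxdv-\iint a\,u(t_1)\,dxdv.
\]
Since $u\ge0$, this bounds both $\sup_t\|u(t)\|_{L^1}$ and the integral of the
negative part of $J_a$ by $CY$. Hence $\|J_a\|_{L^1_{t,x}}\lesssim Y$. The $i$-th
component of $\operatorname{Div}_{t,x}S[u]$ is $\int\xi_i\jp v^{-2}\cT u\,dv$,
which equals $2(J_a-J_1)$ for some $a\in\mathfrak A$. Moreover
$|S[u]|\le\int u\,dv$.

Extend $u$ periodically, and take $0\le\zeta\in C_c^\infty(\R^3)$ equal to $1$ on
$[0,1]^3$. The divergence of $\one_I(t)\zeta(x/L)S[u]$ has total mass at most
$C(1+|I|/L)Y$. Now apply \eqref{eq:Serre} and Lemma \ref{det}.
\end{proof}

\section{Estimates on the collision term}\label{S4}
In this section $(t,x)$ is fixed, and $f\ge0$ is a Schwartz function of $v$. Put
\[
\lambda_0=\int_{\theta\ge\pi/4}b\,(1-c_\theta)\,d\sigma,\qquad
\epsilon_k=\int b\,(5s_\theta/4)^ks_\theta^{-4}\,d\sigma.
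\]
Since $5s_\theta/4<0.9$, we have $\epsilon_k\to0$ as $k\to\infty$. We choose
$k_0\ge l$ so that $8\epsilon_k\le\lambda_0$ for $k\ge k_0$, and we fix such a $k$.
Let $\phi=C_k\jp v^{-2k}$, with $C_k$ so large that $\phi\ge4\mu$. Define
\begin{gather*}
g=\jp v^k(f-\phi)_+,\qquad E=\{f>\phi\},\qquad Z=\int_E\phi\,dv,\\
V_r=Z^{1/(2r)}+[\jp v^l(f-\phi)_+]_r .
\end{gather*}
By \eqref{eq:N},
\begin{equation}\label{eq:V}
Z\lesssim1,\qquad\|f\|_{L^1_4}\lesssim1+V_2,\qquad
V_r^{2r}\lesssim Z+\cN(g^{3r/2})^{4/3}\quad(r=2,4).
\end{equation}

\subsection{The part above the threshold}
For $u=g^p$, the quantity $J_a$ of Proposition \ref{Str} is
\[
J_{a,p}=p\int a\jp v^kg^{p-1}Q(f,f)\,dv.
\]
To estimate it we use the functionals
\[
\cA(u)=\iint|v-v_*|^\gamma f_*u\,dvdv_*,\qquad
\cR(u)=\iint|v-v_*|^\gamma\frac{\jp{v_*}^2}{\jp v}f_*u\,dvdv_*.
\]
The damping produced by a large polynomial weight is well known
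\cite{DM1,HJ,AMSY}. We need it in a form which involves no lower bound on $f$ and
is polynomial in $p$.

\begin{lem}\label{weighted}
There is $c_0>0$ such that, for $p\ge3$, $a\in\mathfrak A$ and $u=ag^p$,
\[
J_{a,p}\le-c_0\big(\cA(u)+\cD(f,\sqrt u)\big)+Cp^3\cR(u+\phi\one_E).
\]
\end{lem}

\begin{proof}
We compute with $b\one_{\theta>\epsilon}$ in place of $b$, so that all integrals
converge absolutely. The constants are uniform for $\epsilon<\pi/4$, and we let
$\epsilon\to0$ at the end. Put
\[
w=a^{1/p}\jp v^k,\quad G=w(f-\phi)_+,\quad m=w\phi,\quad U=u+\phi\one_E,\quad
e=\theta^2\jp{v_*}^2.
\]
Then $u=G^p$, and $wf\le G+m$ with equality on $E$. With $z=\jp v^{1-k}$ we have
$m\lesssim z/\jp v$ and $z^p\lesssim\phi$. Therefore
\begin{equation}\label{eq:m}
mG^{p-1}+m^2G^{p-2}\lesssim U/\jp v.
\end{equation}
By \eqref{eq:reg},
\begin{equation}\label{eq:err}
\int Bf_*\,e\Big(\frac U{\jp v}+\frac{U'}{\jp{v'}}\Big)\lesssim\cR(U).
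\end{equation}

\emph{Expansion of the weight.} Write
$\sigma=\cos\theta\,\frac{v-v_*}{|v-v_*|}+\sin\theta\,\mathbf n$, with $\mathbf n$
a unit vector orthogonal to $v-v_*$. Let $y=\tan(\theta/2)\jp{v_*}/\jp v$, which
does not depend on $\mathbf n$. Then
\[
v'-v=c_\theta s_\theta|v-v_*|\mathbf n-s_\theta^2(v-v_*),\qquad
\jp{v'}^2=c_\theta^2\jp v^2(1+2\kappa y+y^2).
\]
Here $\kappa=|v-v_*|(v\cdot\mathbf n)/(\jp v\jp{v_*})$ is odd in $\mathbf n$, and
$|\kappa|\le1$ because $|v-v_*||v\cdot\mathbf n|\le|v\times v_*|$.

Let $y_0=1/(10kp)$. Define $\rho=w'/(c_\theta^kw)$ if $y\le y_0$, and $\rho=1$
otherwise. For $y\le y_0$ we have
\[
\rho^p=\frac{a'}a(1+2\kappa y+y^2)^{kp/2},\qquad|v'-v|\le\frac34\jp v.
\]
Use Taylor's formula, \eqref{eq:a} and $|v-v_*|\le\jp v\jp{v_*}$. They show that
$a'/a-1$ is $O(y)$, and that it is the sum of a term odd in $\mathbf n$ and a term
$O(e/\jp v)$. The other factor is $1+kp\kappa y+O(p^2y^2)$. As
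$y^2\lesssim e/\jp v$, we obtain
\begin{equation}\label{eq:rho}
\rho^p-1=(\text{odd in }\mathbf n)+O(p^2e/\jp v),\qquad
(\rho^p-1)^2\lesssim p^2e/\jp v.
\end{equation}

By \eqref{eq:weak}, $J_{a,p}=p\int Bf_*f\,(w'G'^{p-1}-wG^{p-1})$. Hence
$J_{a,p}\le I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=p\int Bf_*\big(c_\theta^k\rho\,GG'^{p-1}-u\big),&
I_2&=p\int Bf_*\big(\one_{y\le y_0}w'\phi\,G'^{p-1}-mG^{p-1}\big),\\
I_3&=p\int B\one_{y_0<y\le4}f_*f\,w'G'^{p-1},&
I_4&=p\int B\one_{y>4}f_*f\,w'G'^{p-1}.
\end{align*}

\emph{Estimate of $I_1$.} For $X,Y\ge0$, the weighted inequality of the means gives
\[
pXY^{p-1}\le X^p+(p-1)Y^p-(X^{p/2}-Y^{p/2})^2.
\]
Take $X=\rho G$ and $Y=c_\theta^{(3+\gamma)/p}G'$. Then
$c_\theta^k\rho GG'^{p-1}=c_\theta^\beta XY^{p-1}$, where
$\beta=k-(3+\gamma)(p-1)/p\in[1,k]$. Put
$\cD_1=\int Bf_*c_\theta^\beta(X^{p/2}-Y^{p/2})^2$. By \eqref{eq:reg},
\eqref{eq:rho} and \eqref{eq:err},
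\begin{align*}
I_1&\le\int Bf_*\big(p(c_\theta^\beta-1)+c_\theta^\beta(\rho^p-1)\big)u-\cD_1\\
&\le-p\lambda_0\cA(u)-\cD_1+Cp^2\cR(U).
\end{align*}
Since $(\rho^{p/2}c_\theta^{-(3+\gamma)/2}-1)^2\lesssim(\rho^p-1)^2+\theta^4$, we
also have
\begin{equation}\label{eq:D1}
\cD(f,\sqrt u)\lesssim\cD_1+\cA(u)+p^2\cR(U).
\end{equation}

\emph{Estimate of $I_4$.} If $y>4$, then
$\jp{v'}\le c_\theta\jp v(1+y)\le\frac54s_\theta\jp{v_*}$. Thus
$f_*w'\le2(5s_\theta/4)^k(G_*+m_*)$ and $m_*\le2m'$. We use
$G_*G'^{p-1}\le u_*+u'$, \eqref{eq:m} and \eqref{eq:sing}, and then exchange $v$
and $v_*$. This gives $I_4\le4p\epsilon_k\cA(u)+Cp\cR(U)$. By the choice of $k$ and
\eqref{eq:D1}, there is $c_0>0$ such that
\[
I_1+I_4\le-2c_0\big(\cA(u)+\cD(f,\sqrt u)\big)+Cp^2\cR(U).
\]

\emph{Estimate of $I_3$.} If $y_0<y\le4$, then $\jp{v'}\le5\jp v$. Hence
$fw'\lesssim G+m'$, and so $fw'G'^{p-1}\lesssim U+U'$. Moreover
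$1\le(y/y_0)^2\lesssim p^2e/\jp v\lesssim p^2e/\jp{v'}$. By \eqref{eq:err},
$I_3\lesssim p^3\cR(U)$.

\emph{Estimate of $I_2$.} Let
$\tau=(\phi/\phi'-c_\theta^{3+\gamma})\one_{y\le y_0}$. We apply \eqref{eq:reg} to
the term $mG^{p-1}$ and discard the negative contribution of $y>y_0$. This gives
\[
I_2\le p\int Bf_*\tau m'G^{p-1}+p\int Bf_*\tau m'(G'^{p-1}-G^{p-1}).
\]
For $y\le y_0$ we have $\phi/\phi'=c_\theta^{2k}(1+2\kappa y+y^2)^k$, $m'\sim m$
and $|m'-m|\lesssim m\sqrt e$. Therefore $\tau^2\lesssim e$ and
$\tau m'=(\text{odd in }\mathbf n)+O(me)$. By \eqref{eq:m} and \eqref{eq:err}, the
first term is at most $Cp\cR(U)$. Next,
\[
|G'^{p-1}-G^{p-1}|\le2|\sqrt{u'}-\sqrt u|\max(G,G')^{p/2-1}.
\]
So the second term is at most
\[
c_0\cD(f,\sqrt u)+Cp^2\int Bf_*e\,(m^2G^{p-2}+m'^2G'^{p-2})
\le c_0\cD(f,\sqrt u)+Cp^2\cR(U).
\]
Adding the four estimates proves the lemma.
\end{proof}

We now bound $\cR$. The idea is that a collision rarely sends a small set of
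velocities into itself. Hence a concentrated $u$ is controlled by the dissipation,
and a spread-out $u$ is controlled by $\cN_r$.

\begin{lem}\label{interp}
There is $N_0$ such that, if $u\ge0$ vanishes outside $E$, $r\in\{2,4\}$ and
$0<\delta\le1$, then
\[
\cR(u)\lesssim\delta\big(\cA(u)+\cD(f,\sqrt u)\big)+\delta^{-N_0}V_r\cN_r(u).
\]
\end{lem}

\begin{proof}
For $j\ge0$ let $\Omega_j=\{2^j\le\jp{v_*}<2^{j+1}\}$, $R_j=4^{j+1}/\delta$ and
$\theta_j=R_j^{-1/\nu}$. Let $v_*\in\Omega_j$. If $\jp v>R_j$, then
$\jp{v_*}^2/\jp v\le\delta$. If $\jp v\le R_j$, then
\[
\frac{\jp{v_*}^2}{\jp v}\le\delta R_j
\lesssim\delta\int_{\theta\ge\theta_j}b\,d\sigma,\qquad\jp{v'}\le2R_j,\qquad
B\one_{\theta\ge\theta_j}\lesssim R_j^{2+2/\nu}.
\]
In the latter case we use $u\le2(\sqrt u-\sqrt{u'})^2+2\min(u,u')$ and write the
minimum as an integral over level sets. We obtain
\[
\cR(u)\lesssim\delta\big(\cA(u)+\cD(f,\sqrt u)\big)
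+\sum_jR_j^{2+2/\nu}\int_0^\infty
\Theta_j(f\one_{\Omega_j},\Sigma_{j,\lambda})\,d\lambda,
\]
where $\Sigma_{j,\lambda}=\{u>\lambda,\ \jp v\le2R_j\}$ and
\[
\Theta_j(F,\Sigma)=\iiint_{\theta_j\le\theta\le\pi/2}
F_*\one_\Sigma(v)\one_\Sigma(v')\,d\sigma dvdv_*.
\]
Clearly $\Theta_j\lesssim\|F\|_{L^1}|\Sigma|$, and by \eqref{eq:sing},
\begin{equation}\label{eq:T1}
\Theta_j(F,\Sigma)\lesssim\theta_j^{-3}\|F\|_{L^\infty}|\Sigma|^2.
\end{equation}
Applying both bounds to the level sets of $F$, we find
\begin{equation}\label{eq:T2}
\Theta_j(F,\Sigma)\lesssim\theta_j^{-3}|\Sigma|
\int_0^\infty\min\big(|\{F>z\}|,|\Sigma|\big)dz
\lesssim\theta_j^{-3}\|F\|_{L^{r,\infty}}|\Sigma|^{2-1/r}.
\end{equation}

Split $f\le(f-\phi)_++\phi$, and let $\Sigma=\Sigma_{j,\lambda}$. For the first
part we use \eqref{eq:T2} and
$\|(f-\phi)_+\one_{\Omega_j}\|_{L^{r,\infty}}\lesssim2^{-j(l-2)}V_r$. For the
second part we use \eqref{eq:T1} and $\phi\one_{\Omega_j}\lesssim4^{-jk}$. Since
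$\Sigma\subset E$, we have $|\Sigma|\lesssim R_j^{2k}Z$. Together with
$|\Sigma|\lesssim R_j^3$, this gives
$|\Sigma|^{1/r}\lesssim R_j^{k/2+1}Z^{1/(2r)}$. Finally,
$|\Sigma|\lesssim R_j^4\,\omega(u>\lambda)$. The sum over $j$ is therefore at most
\[
CV_r\cN_r(u)\sum_jR_j^{10+5/\nu}\big(2^{-j(l-2)}+4^{-jk}R_j^{k/2+1}\big).
\]
Since $k\ge l=23+10/\nu$, the $j$-th term of the last series is
$O(2^{-j}\delta^{-N_0})$.
\end{proof}

\begin{prop}\label{high}
There is $N$ such that, for $p\ge3$, $a\in\mathfrak A$ and $r\in\{2,4\}$,
\[
J_{a,p}\le Cp^N\big(V_r\cN_r(g^p)+(1+V_2)Z\big).
\]
Moreover $(1+V_2)Z\lesssim V_2^4$.
\end{prop}

\begin{proof}
Combine Lemmas \ref{weighted} and \ref{interp}, with $\delta$ a small multiple of
$p^{-3}$. Since $\gamma\le1$, we have
$\cR(\phi\one_E)\le\|f\|_{L^1_3}Z\lesssim(1+V_2)Z$. The last assertion follows from
$Z\le V_2^4$ and $Z\lesssim Z^{3/4}\le V_2^3$.
\end{proof}

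\subsection{The part near equilibrium}
It remains to control $Z$ globally in time. Fix an even function $\Psi\in C^2(\R)$
which is non-decreasing on $[0,\infty)$, equals $|z|^3$ for $|z|\le1$, and is
constant for $|z|\ge2$. Put
\[
u_\flat=\mu\Psi(f-\mu),\qquad\cM=\cN(u_\flat)+\cN(g^3).
\]
By \eqref{eq:N}, and since $\phi\ge\mu$,
\begin{equation}\label{eq:M}
\int(u_\flat^{1/3}+g)\,d\omega\lesssim\cM^{1/3},\qquad
|f-\mu|\le(f-\phi)_++\min(|f-\mu|,\phi).
\end{equation}

\begin{prop}\label{lowpart}
For $a\in\mathfrak A$ and $\psi=a\mu\Psi'(f-\mu)$,
\[
\Big|\int\psi\,Q(f,f)\,dv\Big|+Z+\|f-\mu\|^4_{L^1_4}\lesssim D(f)+\cM^{4/3}.
\]
\end{prop}

\begin{proof}
Let $X=ff_*$ and $X'=f'f'_*$. Then
$\int\psi\,Q(f,f)dv=-\frac12\int B(X'-X)(\psi'-\psi)$, and
\[
|X'-X|=(\sqrt{X'}-\sqrt X)^2+2|\sqrt{X'}-\sqrt X|\sqrt{\min(X,X')}.
\]
The function $\psi$ is bounded and vanishes where $f\ge3$. Hence
$\min(X,X')\le3(f_*+f'_*)$ wherever $\psi'\ne\psi$. By \eqref{eq:ADVW} and the
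symmetry between pre- and post-collisional velocities,
\[
\Big|\int\psi\,Q(f,f)\,dv\Big|\lesssim D(f)+\cD(f,\psi).
\]
It is thus enough to prove
\begin{equation}\label{eq:goal}
\cD(f,\psi)+Z+\|f-\mu\|^4_{L^1_4}\lesssim D(f)+\cM^{4/3}.
\end{equation}
As in the theory of hydrodynamic limits \cite{GSR}, we work with
$h=\sqrt f-\sqrt\mu$. The square root of a non-negative Schwartz function has a
rapidly decreasing gradient, so $\tn h<\infty$. Let $\eta\in(0,1)$ be a small
constant, to be fixed in Case 1.

\emph{Case 1: $\|h\|_{L^2_4}\le\eta$.} Put $h_1=\mathbf Ph$, $h_2=h-h_1$ and
$A=\|h_1\|_{L^2}$. The linear part of $\sqrt{X'}-\sqrt X$ in $h$ is the expression
squared in $(\mathcal Lh,h)$, and the remainder is $h'h'_*-hh_*$. Hence, by Lemma
\ref{triple},
\begin{align*}
\tn{h_2}^2&\lesssim D(f)+\int B(h'h'_*-hh_*)^2\le D(f)+4\cD(h^2,h)\\
&\lesssim D(f)+\|h\|^2_{L^2_2}\big(\tn{h_2}^2+A^2\big).
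\end{align*}
We have $\|h\|_{L^2_2}\le\eta$, and also
\[
\|h\|^2_{L^2_2}\lesssim A^2+\|h_2\|_{L^2}\|h_2\|_{L^2_4}
\lesssim A^2+\eta\|h_2\|_{L^2}.
\]
For small $\eta$ it follows that $\tn{h_2}^2\lesssim D(f)+A^4$.

For small $\eta$ we also have $|h_1|\le\min(1,\sqrt\phi/4)$. In particular
$|h_1|\le\min(|h|,1)+|h_2|$. On the unit ball,
$\min(|h|,1)\lesssim u_\flat^{1/3}$. All norms on the range of $\mathbf P$ are
equivalent, so \eqref{eq:M} gives
\[
A\lesssim\int_{|v|\le1}|h_1|\,dv\lesssim\cM^{1/3}+\|h_2\|_{L^2}.
\]
Thus $A^4\lesssim\cM^{4/3}+\eta^2\tn{h_2}^2$. We now fix $\eta$ so small that
\begin{equation}\label{eq:micro}
\tn{h_2}^2+A^4\lesssim D(f)+\cM^{4/3}.
\end{equation}

On $E$ we have $h\ge\sqrt\phi/2$, and hence $h_2\ge\sqrt\phi/4$. So
$Z\le16\|h_2\|^2_{L^2}$. Next,
$\|f-\mu\|_{L^1_4}\lesssim\|h\|_{L^2}+\|h\|^2_{L^2_2}\lesssim\|h\|_{L^2}$, and
$\|h\|^4_{L^2}\lesssim A^4+\|h_2\|^2_{L^2}$. To treat $\cD(f,\psi)$, write
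$\jp v\psi(v)=\Xi(v,h_2(v))$, where
\[
\Xi(v,z)=\jp va\mu\Psi'(Y),\qquad Y=(\sqrt\mu+h_1+z)^2-\mu.
\]
On the support of $\Xi$ we have $|z|\lesssim1$ and
$|Y|+|\nabla_vY|\lesssim A+|z|$. Since $|\Psi'(Y)|\lesssim Y^2$ and
$|\Psi''(Y)|\lesssim|Y|$,
\[
|\partial_z\Xi|\lesssim1,\qquad|\Xi|+|\nabla_v\Xi|\lesssim\mu^{1/2}(A^2+|z|).
\]
Insert these bounds into the difference quotient form of the $H^{\nu/2}$ norm, with
increments of length at most $1$. We get
$\|\jp v\psi\|_{H^{\nu/2}}\lesssim A^2+\|h_2\|_{H^{\nu/2}}$. As
$\|f\|_{L^1_4}\lesssim1$, Lemma \ref{triple} gives
$\cD(f,\psi)\lesssim A^4+\tn{h_2}^2$. Now \eqref{eq:goal} follows from
\eqref{eq:micro}.

\emph{Case 2: $\|h\|_{L^2_4}>\eta$.} We use $h^2\le|f-\mu|$ and \eqref{eq:M}. The
minimum in \eqref{eq:M} is at most $C_Ru_\flat^{1/3}$ for $|v|\le R$, and at most
$\phi$ for $|v|>R$. Hence $\eta^2\le C_R\cM^{1/3}+C/R$. Taking $R$ large shows that
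$\cM\gtrsim1$. By \eqref{eq:V}, $1+\|f\|_{L^1_4}\lesssim\cM^{1/3}$. This bounds the
last two terms on the left of \eqref{eq:goal}.

Now write $\psi(v)=\tilde\Xi(v,\sqrt{f(v)})$, with
$\tilde\Xi(v,z)=a\mu\Psi'(z^2-\mu)$. Then $|\partial_z\tilde\Xi|\lesssim1$ and
$|\tilde\Xi|+|\nabla_v\tilde\Xi|\lesssim\mu^{1/2}$. Therefore
\[
(\psi'-\psi)^2\lesssim(\sqrt{f'}-\sqrt f)^2
+\theta^2|v-v_*|^2(\mu^{1/2}+\mu'^{1/2}).
\]
By \eqref{eq:ADVW} and \eqref{eq:reg},
$\cD(f,\psi)\lesssim D(f)+(1+\|f\|_{L^1_4})^2\lesssim D(f)+\cM^{4/3}$.
\end{proof}

\section{A priori estimates}\label{S5}
In this section $f$ is a regular solution on $[0,T]\times\TT^3_L$, and $T\le L$.
The quantities of Section \ref{S4} are now functions of $(t,x)$. All the norms below
are finite, so they may be absorbed.

\begin{prop}\label{apriori}
There is $\varepsilon_1>0$ such that $\cE(f_0)\le\varepsilon_1$ implies
\[
\sup_{t\le T}\cE(f(t))+\int_0^T\!\!\int\big(\|f-\mu\|^4_{L^1_4}+V_2^4\big)dxdt
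\lesssim\cE(f_0).
\]
\end{prop}

\begin{proof}
By \eqref{eq:V} and Proposition \ref{lowpart}, $V_2^4\lesssim D(f)+\cM^{4/3}$.
Proposition \ref{high} then gives
\[
J_{a,3}\lesssim V_2\cM+V_2^4\lesssim D(f)+\cM^{4/3}.
\]
By Proposition \ref{lowpart}, $\int a\cT u_\flat\,dv$ has the same bound. Put
$Y(t)=\|\cM\|_{L^{4/3}([0,t]\times\TT^3_L)}$. We apply Proposition \ref{Str} to
$g^3$ and to $u_\flat$. At $t=0$ both have $L^1$ norm at most $C\cE(f_0)$. With
\eqref{eq:H} we obtain
\begin{equation}\label{eq:boot}
\|g(t)\|^3_{L^3_{x,v}}+Y(t)\le C\cE(f_0)+CY(t)^{4/3}.
\end{equation}
The function $Y$ is continuous and $Y(0)=0$. So for small $\varepsilon_1$ the left
side of \eqref{eq:boot} is at most $2C\cE(f_0)$ on $[0,T]$. Hence
$\iint(D(f)+\cM^{4/3})dxdt\lesssim\cE(f_0)$, which bounds the space-time integral
in the statement.

Finally, $\min(|f-\mu|,\phi)\le2\sqrt\phi\,|\sqrt f-\sqrt\mu|$. By \eqref{eq:M},
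\[
\jp v^{3k}|f-\mu|^3\lesssim g^3+(\sqrt f-\sqrt\mu)^2.
\]
The integral of the last term is at most $H(f(t))\le H(f_0)$.
\end{proof}

The next estimate needs no smallness. Its second part is an iteration of
Moser--Alikakos type \cite{Al}, in which Proposition \ref{Str} replaces the Sobolev
inequality.

\begin{prop}\label{Moser}
Suppose that $\|V_2\|_{L^4_{t,x}}+\|g(0)\|_{L^3_{x,v}}\le K_0$. Then, for
$3\le p\le\infty$,
\[
\sup_{t\le T}\|g(t)\|_{L^p_{x,v}}\le C(p,K_0)\big(1+\|g(0)\|_{L^p_{x,v}}\big).
\]
\end{prop}

\begin{proof}
In this proof constants may depend on $K_0$. For $I=[t_1,t_2]\subset[0,T]$ and
$p<\infty$, put
\[
X_p(I)=\sup_{t\in I}\|g(t)\|_{L^p}^p+\|\cN(g^p)\|_{L^{4/3}(I\times\TT^3_L)},
\qquad X_p=X_p([0,T]).
\]
Propositions \ref{Str} and \ref{high}, with $r=2$, give
\[
X_p(I)\le C\|g(t_1)\|^p_{L^p}
+Cp^N\big(\|V_2\|_{L^4(I\times\TT^3_L)}X_p(I)+1\big).
\]
Divide $[0,T]$ into intervals on which $Cp^N\|V_2\|_{L^4}\le1/2$. Their number is
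bounded in terms of $p$ and $K_0$. Hence $X_p\le C_p(1+\|g(0)\|^p_{L^p})$, which is
the claim for finite $p$.

Let $M=1+\|g(0)\|_{L^\infty}$, so that $\|g(0)\|^p_{L^p}\lesssim M^{p-3}$. We have
just shown that $X_3\lesssim1$ and $X_6\lesssim M^3$. By \eqref{eq:V},
$\|V_4\|_{L^8_{t,x}}\lesssim M^{1/2}$.

The function $z(\lambda)=\omega(g^p>\lambda)^{3/2}$ is non-increasing, and its
integral is $\cN(g^p)$. Thus $\lambda z(\lambda)\le\cN(g^p)$ and
$\int\lambda z^2d\lambda\le\cN(g^p)^2$. By H\"older's inequality,
\[
\cN_4(g^{2p})=2\int_0^\infty(\lambda z)^{5/6}(\lambda z^2)^{1/6}d\lambda
\le2\cN(g^{2p})^{5/6}\cN(g^p)^{1/3}.
\]
We apply Propositions \ref{Str} and \ref{high} again, now with $r=4$. Since
$\frac18+\frac58+\frac14=1$, H\"older's inequality in $(t,x)$ yields
\[
X_{2p}\lesssim M^{2p-3}+p^N\big(M^{1/2}X_{2p}^{5/6}X_p^{1/3}+1\big).
\]
By Young's inequality, $X_{2p}\lesssim M^{2p-3}+p^{6N}(M^3X_p^2+1)$. So the numbers
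$x_p=1+M^{3-p}X_p$ satisfy $x_{2p}\le Cp^{6N}x_p^2$ and $x_3\le C$. The series
$\sum p^{-1}\log(Cp^{6N})$ over $p=3\cdot2^j$ converges. Hence $x_p^{1/p}$ is
bounded along this sequence, and letting $j\to\infty$ gives
$\|g(t)\|_{L^\infty}\lesssim M$.
\end{proof}

\section{Continuation and global existence}\label{S6}

\begin{proof}[Proof of Theorem \ref{crit}]
Since $V_2\lesssim1+\|f\|_{L^2_l}$, we have $V_2\in L^{q_1}_tL^{q_2}_x$ and
$(1+V_2)Z\in L^1_{t,x}$ on $(0,T)\times\TT^3_L$. Let $I=[t_1,t_2]\subset[0,T)$ with
$T-t_1\le L$. By \eqref{eq:N}, $X_3(I)$ controls $\cN(g^3)$ in $L^\infty_tL^1_x$
and in $L^{4/3}_{t,x}$. By interpolation it controls $\cN(g^3)$ in
$L^{q_1'}_tL^{q_2'}_x$. Propositions \ref{Str} and \ref{high} therefore give
\[
X_3(I)\lesssim\|g(t_1)\|^3_{L^3}+\|V_2\|_{L^{q_1}(t_1,T;L^{q_2}_x)}X_3(I)
+\|(1+V_2)Z\|_{L^1_{t,x}}.
\]
As $q_1<\infty$, the middle term is absorbed when $t_1$ is close to $T$. Then
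$X_3(I)$ stays bounded as $t_2\to T$, and $V_2\in L^4((t_1,T)\times\TT^3_L)$ by
\eqref{eq:V}. Proposition \ref{Moser} shows that $\jp v^kf$ is bounded on $[0,T)$.

By Lemma \ref{barrier}, the density is bounded below on $[0,T)$. Thus Lemma
\ref{IS} applies, and $f$ extends as a regular solution to $t=T$. We restart from
$f(T)$ by Lemma \ref{local}. The two pieces join smoothly, because the equation
determines all time derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\varepsilon_0=\varepsilon_1/2$. We may suppose that $f_0\ne\mu$.

\emph{Approximation.} Let $\chi_n\ge0$ be a mollifier on $\R^6$, and put
\[
z_n=\min(f_0/\mu-1,n)\one_{|x|+|v|\le n},\qquad
f_0^n=\mu+(1-1/n)\,\mu\,(z_n*\chi_n)\ge\mu/n.
\]
The function $\mu(1+z_n)$ lies between $\mu$ and $f_0$. Hence, if the support of
$\chi_n$ is small enough, we have $f_0^n\to f_0$ in $L^1_{\rm loc}$ and
\[
\cE(f_0^n)\le2\cE(f_0),\qquad|f_0^n-\mu|\le2|f_0-\mu|*\chi_n.
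\]
If $f_0$ satisfies \eqref{eq:low}, then so does $f_0^n$, with constants independent
of $n$. Since $f_0^n-\mu$ has compact support, we may regard $f_0^n$ as a datum on
$\TT^3_L$ with $L=8n$.

Let $f^n$ be the maximal regular solution given by Lemma \ref{local}. By
Propositions \ref{apriori} and \ref{Moser}, $\jp v^kf^n$ is bounded as long as the
solution exists and $t\le L$. By Theorem \ref{crit}, $f^n$ exists on $[0,L]$. On
this interval it satisfies \eqref{eq:main} and (i), with integrals over one period
and constants independent of $n$. For (i) we use that
$\jp v^k\min(|f^n-\mu|,\phi)$ is bounded in $L^3_{x,v}\cap L^\infty_{x,v}$.

\emph{Passage to the limit.} Along a subsequence, $\jp v^kf^n$ converges weakly to
$\jp v^kf$ in $L^3(\Omega\times\R^3)$, for every bounded set $\Omega$ of points
$(t,x)$. The bounds \eqref{eq:main} and (i) pass to the limit by convexity. The
local conservation laws pass to the limit because they are linear in $f$.

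By \eqref{eq:weak} and \eqref{eq:main}, $\cT f^n$ is bounded in
$L^2(\Omega;H^{-4}_v)$. Also $f^n$ is bounded in $L^2(\Omega\times\R^3)$. Under
these two bounds, the averaging lemma of \cite{DL} asserts that $\int f^n\chi\,dv$
converges strongly in $L^2_{\rm loc}$ for every $\chi\in C^\infty_c(\R^3)$. For a
test function $\varphi(t,x,v)$, the function $K_\varphi\jp v^{-4}\jp{v_*}^{-4}$ is
continuous and vanishes at infinity. It is therefore a uniform limit of finite sums
of products of test functions of $(t,x)$, of $v$ and of $v_*$. Together with the
bound on $\|f^n\|_{L^1_4}$, this gives
$\int f^nf^n_*K_\varphi\to\int ff_*K_\varphi$. So $f$ is a weak solution.

\emph{Proof of (ii).} By (i) and Lemma \ref{barrier}, the hypotheses of Lemma
\ref{IS} hold on $[0,T]$, uniformly for large $n$. The resulting bounds do not
depend on the period, and they pass to $f$.

\emph{Proof of (iii).} Call $\mathcal U$ the class of solutions described in (iii).
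For $\nu<1$ and $q\ge2$, the stability estimate of Desvillettes and Mouhot
\cite{DM2}, in its differential form, states that non-negative functions of $v$
satisfy
\begin{multline*}
\int\big(Q(f,f)-Q(\tilde f,\tilde f)\big)\operatorname{sgn}(f-\tilde f)\jp v^qdv\\
\le C_q\big(\|\jp v^{q+2}f\|_{W^{1,1}}+\|\jp v^{q+2}\tilde f\|_{W^{1,1}}\big)
\|f-\tilde f\|_{L^1_q}.
\end{multline*}
For $f,\tilde f\in\mathcal U$ with the same datum, put
$y(q,R)=\sup_{t\le T}\int_{|x|\le R}\|f-\tilde f\|_{L^1_q}dx$. A cutoff in $x$ and
Gronwall's lemma give $y(q,R)\le CR^{-1}y(q+1,2R)$, with $C$ independent of $R$. We
iterate four times and use $y(q+4,16R)\le CR^3$. Letting $R\to\infty$ gives
$f=\tilde f$.

To obtain a solution in $\mathcal U$, we run the above construction with
$f_0^n=\mu+\zeta(x/n)(f_0-\mu)$. Here $0\le\zeta\le1$ is smooth, is supported in
the unit ball, and equals $1$ near $0$. For $\gamma+\nu<1$, it is proved in
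\cite{AMUXYb} that non-negative data in the uniformly local Sobolev space
$H^5_{ul}$ with a Gaussian weight have a local solution in the same space, with a
smaller Gaussian weight. The lifespan and the bound obtained there depend only on
the weight and the norm of the datum. By Sobolev embedding and the uniqueness just
proved, these solutions coincide with $f^n$. Hence
$\jp v^q(|f^n|+|\nabla_{x,v}f^n|)$ is bounded on some interval $[0,T_0]$, uniformly
in $n$. Together with (ii), this shows that $f\in\mathcal U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{vac}]
We may suppose that $f_0\ne0$. Let $F_n=\min(f_0,n)\one_{|x|+|v|\le n}$, and
consider the datum $\mu+\lambda F_n(\lambda x,v)$. For fixed $n$, its relative
entropy is $O(\lambda^{-2}\log\lambda)$ as $\lambda\to\infty$. The other term of
$\cE$ does not depend on $\lambda$. Choose $\lambda_n\ge n$ so that
$\cE\le2\|\jp v^kf_0\|^3_{L^3}$. We apply Theorem \ref{main} and undo the scaling.
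This gives weak solutions $f^n$ with data $\mu/\lambda_n+F_n$.

The $L^3$ and $L^4$ norms in \eqref{eq:main} are invariant under \eqref{eq:scale},
so those bounds hold for $f^n-\mu/\lambda_n$. For $p>3$, (i) becomes
\[
\sup_t\|\jp v^k(f^n-\mu/\lambda_n)\|_{L^p}
\le C_p\big(\lambda_n^{3/p-1}+\|\jp v^kf_0\|_{L^p}\big).
\]
We let $n\to\infty$ as in the preceding proof.
\end{proof}

\section{Appendix: a lower bound}
Lower bounds of the following kind are known; see \cite{HST}. We include a short
proof of the version that we need.

\begin{lem}\label{barrier}
Let $f$ be a regular solution on $[0,T]\times\TT^3_L$ with $\jp v^kf\le M$, and
assume \eqref{eq:low}. Then $f\ge\delta_0\exp(-Ce^{Ct})$ for $|v|\le r_0/2$, where
$C$ depends only on $M$, $r_0$ and $B$.
\end{lem}

\begin{proof}
Here constants may depend on $M$ and $r_0$. By the Carleman representation
\cite{Si},
\[
Q(f,F)(v)=\mathrm{p.v.}\!\int K_f(v,z)\big(F(v+z)-F(v)\big)dz+c_f(v)F(v).
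\]
The kernel $K_f\ge0$ is even in $z$, and $c_f$ is a positive multiple of
$f*|\cdot|^\gamma$. For $|v|\le1$ and $\ell>0$ we have $c_f\lesssim1$ and
\[
\int\min(|z|^2,\ell^2)K_f(v,z)\,dz
\lesssim\ell^{2-\nu}\int f_*|v-v_*|^{\gamma+\nu}dv_*\lesssim\ell^{2-\nu}.
\]

Let $d=1-|v|^2/r_0^2$, $\alpha=2\nu/(2-\nu)$ and $W=e^{\Lambda t}d^{-\alpha}$. Put
$F=\delta_0e^{-W}$ where $d>0$, and $F=0$ elsewhere. At a point where $d>0$, take
$\ell=\frac{r_0}8W^{-1/\nu}\le\frac{r_0}8d$. On the ball of radius $\ell$ about
this point, $|\nabla^2W|\lesssim Wd^{-2}$. For $|z|\le\ell$ we use
\[
F(v+z)-F(v)\ge-F(v)\big(W(v+z)-W(v)\big)
\]
and the evenness of $K_f$. For $|z|>\ell$ we use $F(v+z)\ge0$. Since
$\ell^{2-\nu}\lesssim d^2$ by the choice of $\alpha$,
\[
Q(f,F)\ge-CF\big(Wd^{-2}\ell^{2-\nu}+\ell^{-\nu}\big)\ge-CWF.
\]
So $\cT F=-\Lambda WF\le Q(f,F)$ when $\Lambda$ is large.

At $t=0$ we have $F\le f$. Let $C_1>\sup_{|v|\le1}c_f$, and suppose that
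$e^{-C_1t}(f-F)$ has a negative minimum. It is attained at a point with $t>0$ and
$|v|<r_0$. At that point
\[
C_1(f-F)\ge\cT(f-F)\ge Q(f,f-F)\ge c_f(f-F),
\]
which is impossible because $f-F<0$. Hence $f\ge F$.
\end{proof}

\end{document}
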